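# GRACE-LIKE POLYNOMIALS AND NÉEL ORDER.

Claude

*Autonomous unpublished manuscript*

*Abstract. The valence-bond ground states of Affleck, Kennedy, Lieb and Tasaki have been expected since 1988 to show antiferromagnetic long-range order in sufficiently high dimension. We prove this on $\mathbf Z^d$ for every $d\ge3$, including the spin 3 model on the cubic lattice. A valence-bond state is a Grace-like polynomial and is therefore conformally invariant. We turn this invariance into an infrared bound. It follows that the model has a continuum of ground states and that its spectral gap closes.*

*A polynomial that cannot vanish when a circle separates its two groups of variables is forced to have a large group of symmetries. Here we apply these symmetries to a question which is not about zeros: whether a certain quantum antiferromagnet orders.*

**0 Introduction.**

Let $d\ge2$ and $M\ge1$ be integers, and put $S=dM$. Let $\Lambda_L=(\mathbf Z/L\mathbf Z)^d$ with $L\ge4$ even, and write $(-1)^x=(-1)^{x_1+\dots+x_d}$. At each site we place a spin $\mathbf S_x$ of size $S$. Its Hilbert space is the space of polynomials of degree $\le2S$ in a variable $z_x$, with squared norm
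$$\int|f(z)|^2(1+|z|^2)^{-2S-2}\,d^2z .$$
Let $P_{xy}$ be the projection on the states in which the total spin of $x$ and $y$ exceeds $2S-M$. The *AKLT Hamiltonian* [1], [3] is
$$H_L=\sum_{\text{edges }\{x,y\}}P_{xy}.$$
The kernel of $P_{xy}$ consists of the polynomials divisible by $(z_x-z_y)^M$. Counting degrees, one finds that $H_L$ has a unique ground state [11], the *valence-bond state*
$$\Phi_L=\prod_{\text{edges }\{x,y\},\ x\text{ even}}(z_x-z_y)^M .$$
The original model is the case $M=1$.

For $M=1$, correlations decay exponentially on the chain and on the hexagonal lattice [1], [11]. On Cayley trees of coordination number at least 5 there is Néel order, and the same was conjectured for lattices of high dimension [1]. Monte Carlo calculations indicate order already on the cubic lattice [13]. We know of no earlier proof of order on any periodic lattice, for any $M$.

Put
$$\gamma(k)=\frac1d\sum_{i=1}^d\cos k_i,\qquad W_d=\int\frac{dk}{1-\gamma(k)},$$
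where $dk$ is normalized Lebesgue measure on $(\mathbf R/2\pi\mathbf Z)^d$. Our main result (Theorem 8) is that, for all $d\ge3$ and $M\ge1$, every infinite volume limit $\omega$ of the states $\Phi_L$ satisfies
$$\lim_{|x|\to\infty}(-1)^x\,\omega(\mathbf S_0\cdot\mathbf S_x)\ \ge\ (S+1)(S+1-2W_d)\ >\ 0 .$$

The usual way to prove that a continuous symmetry is broken is Gaussian domination [7], [5], [6]. As was observed in [3], $|\Phi_L|^2$ defines a classical model of unit vectors with edge weight $(1+\sigma\cdot\sigma')^M$. Gaussian domination would require this weight to be $e^{J\sigma\cdot\sigma'}$, with $J>0$, times a positive definite kernel. That is impossible, because such a product has infinite rank while our weight has finite rank.

The *key idea* comes from Ruelle [14]. He calls a multiaffine polynomial $P(z_1,\dots,w_n)$ *Grace-like* if it does not vanish when a circle separates the $z_i$ from the $w_j$, and he shows that such polynomials are conformally invariant. The valence-bond state is one of them. Its invariance says that inserting the factor produced by a conformal map, the same at all sites, leaves the partition function unchanged. We let the map vary from edge to edge and show that the partition function can then only decrease in the thermodynamic limit. This takes the place of Gaussian domination.

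The comparison uses chessboard estimates [6]. We need diagonal as well as coordinate mirrors; for earlier uses of diagonal mirrors see [15], [2]. The two kinds require different tori, so we pass from one to the other through the pressure. Folding a cube onto one edge by repeated reflections is an idea from the theory of graph norms [9], [4].

## I. General theory.

**1 Lemma** (conformal invariance).

*$\Phi_L$ is obtained from a Grace-like polynomial by setting the variables at each site equal. For a Möbius map $g(z)=(\alpha z+\beta)/(\alpha' z+\beta')$ with $\alpha\beta'-\beta\alpha'=1$,*
$$\Phi_L((gz_x)_x)=\Phi_L((z_x)_x)\prod_x(\alpha' z_x+\beta')^{-2S}.$$

Replace each edge by $M$ parallel bonds. Give each bond a variable $z$ at its even end and a variable $w$ at its odd end. The product of the factors $z-w$ is Grace-like, and it remains so after symmetrization in the $2S$ variables at each site ([14], Proposition 10). Setting these variables equal gives $\Phi_L$. The formula is the conformal invariance of [14], Proposition 5. It can also be checked on each factor $z_x-z_y$. ∎

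Let $n(z)\in\mathbf S^2$ be the stereographic image of $z$, with $n^3=(|z|^2-1)/(|z|^2+1)$, and put $\sigma_x=(-1)^xn(z_x)$. We write $d\sigma$ for the uniform probability measure on $\mathbf S^2$.

**2 Lemma** (classical representation [3], [11]).

*In the variables $\sigma_x$, the probability measure proportional to $|\Phi_L|^2\prod_x(1+|z_x|^2)^{-2S-2}d^2z_x$ is*
$$\mu_L=\text{const.}\prod_{\{x,y\}}(1+\sigma_x\cdot\sigma_y)^M\prod_xd\sigma_x .$$
*For $x\ne y$, the expectation of $\mathbf S_x\cdot\mathbf S_y$ in the state $\Phi_L$ is*
$$(S+1)^2(-1)^{x+y}\int\sigma_x\cdot\sigma_y\,d\mu_L .$$

The first statement follows from
$$\frac{|z-z'|^2}{(1+|z|^2)(1+|z'|^2)}=\frac{1-n(z)\cdot n(z')}2$$
and the fact that $(1+|z|^2)^{-2}d^2z$ is a multiple of the uniform measure.

For the second, note that $S^3z^k=(k-S)z^k$. A beta integral shows that the mean of $n^3$ in the state $z^k$ is $(k-S)/(S+1)$, and the off-diagonal matrix elements of $n^3$ vanish. Thus $S^3$ has the same matrix elements as multiplication by $(S+1)n^3$. By rotation the same holds for the other components. ∎

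For real $t$ we write
$$\lambda_t(\sigma)=(\cosh t+\sigma^3\sinh t)^{-1}.$$
This is the factor by which the dilation $z\mapsto e^tz$ stretches lengths on the sphere.

**3 Lemma** (the conformal identity).

*For all real $t$,*
$$\int\prod_x\lambda_{(-1)^xt}(\sigma_x)^{2S+2}\,d\mu_L=1 .$$

Substitute $z_x\to e^tz_x$ in the integral giving $\|\Phi_L\|^2$. By Lemma 1, $|\Phi_L|^2$ is multiplied by $e^{2tS}$ for each site. Each $d^2z_x$ is multiplied by $e^{2t}$, and
$$1+e^{2t}|z|^2=e^t(1+|z|^2)/\lambda_t(n(z)).$$
The powers of $e^t$ cancel, leaving the factor $\lambda_t(n(z_x))^{2S+2}$ at each site. Finally, $\lambda_t(n(z_x))=\lambda_{(-1)^xt}(\sigma_x)$. ∎

We now distribute this factor over the edges. A *twist* is a real function $\tau(x,y)$ of ordered pairs of neighbors in $\mathbf Z^d$ such that $\tau(y,x)=-\tau(x,y)$. Put
$$\kappa=\frac{S+1}d,\qquad K_t(\sigma,\sigma')=(1+\sigma\cdot\sigma')^M\,\lambda_t(\sigma)^\kappa\,\lambda_{-t}(\sigma')^\kappa .$$
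Then $K_t(\sigma,\sigma')=K_{-t}(\sigma',\sigma)$. Let $\Gamma\subset\mathbf Z^d$ be a lattice of rank $d$ with no nonzero vector of length $\le2$. If $\tau$ is invariant under $\Gamma$, we define on the torus $\mathbf Z^d/\Gamma$
$$Z_\Gamma(\tau)=\int\prod_{\{x,y\}}K_{\tau(x,y)}(\sigma_x,\sigma_y)\prod_xd\sigma_x ,$$
and we write $Z_L$ when $\Gamma=L\mathbf Z^d$.

We say that $\tau$ has *period* $N$ if it is invariant under $N\mathbf Z^d$. By Lemma A1 in Appendix A, a periodic twist has a *pressure* $p(\tau)$. This is the limit of $\log Z_\Gamma(\tau)$ per site, and it does not depend on the shape of the torus.

A twist is *staggered* if $\tau(x,y)=(-1)^xt$ for some $t$. Since $2d\kappa=2S+2$, Lemma 3 gives
$$p(\tau)=p(0)\qquad\text{if $\tau$ is staggered.}\tag{1}$$

Let $\ell$ be one of the linear forms $x_i$ or $x_i\pm x_j$ ($i\neq j$). Let $\nu$ be $2e_i$ or $e_i\pm e_j$ respectively, so that $\ell(\nu)=2$. For $c\in\mathbf Z$ define the *folding*
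$$\pi_c(x)=x-\Big\lfloor\frac{\ell(x)-c}2\Big\rfloor\nu .$$
It maps $\mathbf Z^d$ onto the slab $c\le\ell\le c+1$. On each slab $c'\le\ell\le c'+1$ it acts as a translation (if $c'-c$ is even) or as a reflection of the lattice (if $c'-c$ is odd). Every edge lies in such a slab, so $\pi_c$ maps edges to edges. For any map $\pi$ with this last property,
$$(\pi^*\tau)(x,y)=\tau(\pi x,\pi y)$$
is again a twist.

**4 Lemma** (folding).

*(a) Let $\Gamma=\Gamma_0\oplus\mathbf Z\,r\nu$, with $\Gamma_0\subset\ker\ell$ and $r$ a positive integer. If $\tau$ is invariant under $\Gamma$, then*
$$\log Z_\Gamma(\tau)\le\frac1{2r}\sum_{c=0}^{2r-1}\log Z_\Gamma(\pi_c^*\tau).$$

*(b) If $\tau$ has period $N$, then each $\pi_c^*\tau$ has period $2N$, and*
$$p(\tau)\le\frac1{2N}\sum_{c=0}^{2N-1}p(\pi_c^*\tau).$$

Note first that $\pi_c(x+\nu)=\pi_c(x)$, and that $\pi_c(x+v)=\pi_c(x)+v$ for $v\in\ker\ell\cap\mathbf Z^d$. This gives the invariance of $\pi_c^*\tau$ needed in (a) and stated in (b).

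The torus in (a) is a cycle of $2r$ layers $X_c=\{\ell=c\}/\Gamma_0$. Let $\mathcal H_c$ be the $L^2$ space of the spins in $X_c$. Define an integral operator $T_c:\mathcal H_{c+1}\to\mathcal H_c$ whose kernel is the product of

- the weights $K$ of the edges joining $X_c$ to $X_{c+1}$, and
- the square roots of the weights of the edges inside $X_c$ and inside $X_{c+1}$.

The kernel is real and continuous, and $Z_\Gamma(\tau)=\operatorname{tr}(T_0T_1\cdots T_{2r-1})$.

For the twist $\pi_c^*\tau$, identify each layer with $X_c$ or $X_{c+1}$ by means of $\pi_c$. The successive operators are then alternately $T_c$ and $T_c^*$, so that
$$Z_\Gamma(\pi_c^*\tau)=\operatorname{tr}\big((T_cT_c^*)^r\big)=\|T_c\|_{2r}^{2r},$$
where $\|\cdot\|_{2r}$ is the Schatten norm. Hölder's inequality $|\operatorname{tr}(T_0\cdots T_{2r-1})|\le\prod_c\|T_c\|_{2r}$ proves (a).

For (b), let $L$ be a large multiple of $2N$. If $\ell=x_i$, take $\Gamma=L\mathbf Z^d$. If $\ell=x_i\pm x_j$, take the lattice generated by $L(e_i+e_j)$, $L(e_i-e_j)$ and the $Le_k$ with $k\ne i,j$. In both cases (a) applies. Since $\pi_{c+2N}=\pi_c+N\nu$, the twist $\pi_c^*\tau$ depends only on $c$ modulo $2N$. Divide by the number of sites and let $L\to\infty$, using Lemma A1. ∎

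**5 Proposition** (twists of period 2).

*If $\tau$ has period 2, then $p(\tau)\le p(0)$.*

Let $\mathcal T$ be the set of twists of period 2 whose values are among those of $\tau$. It is finite, so $p$ attains a maximum on it. It suffices to show that this maximum is attained at a staggered twist, since (1) then applies.

Fix $j\in\{2,\dots,d\}$, and put $u=x_1+x_j$, $v=x_1-x_j$. A folding for $u$ changes only $u$, and a folding for $v$ changes only $v$. Their composite $\pi_{c,c'}$ replaces $(u,v)$ by
$$\big(c+((u-c)\bmod2),\ c'+((v-c')\bmod2)\big)$$
and leaves the other $d-2$ coordinates unchanged. Since $u\equiv v\pmod2$, the new pair depends only on the parity of $x_1+x_j$. Therefore $\pi_{c,c'}^*$ maps $\mathcal T$ into itself.

Let $\tau'\in\mathcal T$. By two applications of Lemma 4(b), $p(\tau')$ is at most an average of finitely many numbers $p(\pi^*_{c,c'}\tau')$, in which $c=c'=0$ has positive weight. Hence, if $\tau'$ maximizes $p$ on $\mathcal T$, so does $\pi_{0,0}^*\tau'$.

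Write $\varphi_j=\pi_{0,0}$. This map replaces $(x_1,x_j)$ by $((x_1+x_j)\bmod2,\ 0)$. Starting from a maximizer $\tau'$ and taking $j=2,\dots,d$ in turn, we find that $\varphi^*\tau'$ is a maximizer, where
$$\varphi(x)=\varphi_2\circ\dots\circ\varphi_d(x)=\big((x_1+\dots+x_d)\bmod2,\ 0,\dots,0\big).$$
But $(\varphi^*\tau')(x,y)=(-1)^x\tau'(0,e_1)$, which is staggered. ∎

From now on $\mu$ is any weak limit of the $\mu_L$ along a sequence of even $L\to\infty$, and $\langle\cdot\rangle$ denotes integration with respect to $\mu$. This measure is invariant under lattice translations and under simultaneous rotations of the $\sigma_x$.

**6 Proposition** (conformal domination).

*If the twist $\tau$ vanishes on all but finitely many edges, then*
$$\Big\langle\prod_x\prod_{y\sim x}\lambda_{\tau(x,y)}(\sigma_x)^\kappa\Big\rangle\le1 .$$

Call the integrand $B$. It is a continuous function of finitely many spins. For large $L$ we may regard $\tau$ as a twist on $\Lambda_L$, and then
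$$\int B\,d\mu_L=Z_L(\tau)/Z_L(0).$$
Apply Lemma 4(a) successively with $\ell=x_1,\dots,x_d$. This gives
$$\log Z_L(\tau)\le L^{-d}\sum_{a\in\Lambda_L}\log Z_L(\tau^a),$$
where $\tau^a$ is the pull-back of $\tau$ by the map $x\mapsto a+((x-a)\bmod2)$, taken coordinate by coordinate.

The twist $\tau^a$ has period 2 and depends only on the values of $\tau$ on the cube $a+\{0,1\}^d$. It is zero unless $a$ belongs, modulo $L$, to a fixed finite set $A$. For $a\in A$ it does not depend on $L$ when $L$ is large. Thus
$$\log\int B\,d\mu_L\le\sum_{a\in A}\frac{\log Z_L(\tau^a)-\log Z_L(0)}{L^d}.$$
The right-hand side tends to $\sum_{a\in A}(p(\tau^a)-p(0))$, which is $\le0$ by Proposition 5. ∎

## II. Further results.

By Bochner's theorem there is an even probability measure $\rho$ on $(\mathbf R/2\pi\mathbf Z)^d$ such that
$$\langle\sigma_0\cdot\sigma_x\rangle=\int e^{ik\cdot x}\,d\rho(k).$$

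**7 Proposition** (infrared bound).

*On the complement of $k=0$,*
$$d\rho(k)\le\frac2{S+1}\,\frac{dk}{1-\gamma(k)} .$$

Let $f$ be a real function on $\mathbf Z^d$ with finite support, and write $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$. We use Proposition 6 with $\tau(x,y)=t(f(y)-f(x))$. Since
$$\log\lambda_s(\sigma)=-s\sigma^3-\tfrac12s^2\big(1-(\sigma^3)^2\big)+O(s^3),$$
we have, uniformly in the spins,
$$\log B=-\kappa t\,(\sigma^3,\Delta f)-\frac{\kappa t^2}2\sum_x\sum_{y\sim x}(f(y)-f(x))^2\big(1-(\sigma_x^3)^2\big)+O(t^3).$$
Here $(\cdot,\cdot)$ is the scalar product of $\ell^2(\mathbf Z^d)$. Rotation invariance gives $\langle\sigma_x^3\rangle=0$ and $\langle(\sigma_x^3)^2\rangle=1/3$. Also $\sum_x\sum_{y\sim x}(f(y)-f(x))^2=2(f,-\Delta f)$. Hence
$$\langle B\rangle=1+t^2\Big[\frac{\kappa^2}2\big\langle(\sigma^3,\Delta f)^2\big\rangle-\frac{2\kappa}3(f,-\Delta f)\Big]+O(t^3).$$
By Proposition 6 the bracket is $\le0$.

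The same holds for the components $\sigma^1$ and $\sigma^2$. Adding the three inequalities and writing $E(k)=2d(1-\gamma(k))$, we obtain
$$\int E^2|\hat f|^2\,d\rho\le\frac4\kappa\int E\,|\hat f|^2\,dk .$$
As $\rho$ and $E$ are even, this extends to complex $f$ by adding the inequalities for the real and imaginary parts. Every nonnegative continuous function is a uniform limit of functions $|\hat f|^2$, so $E^2\,d\rho\le(4/\kappa)E\,dk$. Finally, $E$ vanishes only at $0$, and $\kappa d=S+1$. ∎

**8 Theorem** (Néel order).

*Let $d\ge3$ and $M\ge1$. Let $\omega$ be a limit of the states $\Phi_L$ along a sequence of even $L\to\infty$. Then the following limit exists and satisfies*
$$\lim_{|x|\to\infty}(-1)^x\,\omega(\mathbf S_0\cdot\mathbf S_x)\ge(S+1)(S+1-2W_d)>0 .$$
*For the spin 3 model on $\mathbf Z^3$ the lower bound exceeds $3.86$.*

Watson [16] computed $W_3=1.5163\ldots$. For $d\ge3$, $\gamma$ is the average, over all triples of coordinates, of the corresponding three-dimensional function. Since $s\mapsto1/(1-s)$ is convex, $W_d\le W_3$. Thus
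$$2W_d<3.04<4\le S+1 .$$

Passing to a subsequence, we may assume that $\mu_L\to\mu$. Put $m^2=\rho(\{0\})$. By Proposition 7, the rest of $\rho$ has an integrable density and total mass at most $2W_d/(S+1)$. Therefore
$$m^2\ge1-\frac{2W_d}{S+1}.$$
By the Riemann–Lebesgue lemma, $\langle\sigma_0\cdot\sigma_x\rangle\to m^2$ as $|x|\to\infty$. By Lemma 2, for $x\ne0$,
$$(-1)^x\omega(\mathbf S_0\cdot\mathbf S_x)=(S+1)^2\langle\sigma_0\cdot\sigma_x\rangle ,$$
and the theorem follows. ∎

**9 Corollary** (broken symmetry).

*Let $d\ge3$. For each unit vector $e\in\mathbf R^3$ there is a state $\omega_e$ of the infinite system such that $\omega_e(P_{xy})=0$ for every edge and*
$$(-1)^x\,\omega_e(e\cdot\mathbf S_x)\ge\big((S+1)(S+1-2W_d)\big)^{1/2}\qquad\text{for all }x .$$
*In particular there is a continuum of ground states.*

Under $\mu_L$, the conditional law of the spins in a finite set $V$, given the other spins, has density proportional to the product of $(1+\sigma_x\cdot\sigma_y)^M$ over the edges meeting $V$. The normalizing integral is positive and continuous in the outside spins. Hence $\mu$ has the same conditional laws.

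By the ergodic theorem, the averages of $\sigma_x$ over large cubes converge to a random vector $\mathbf m$. It is translation invariant and measurable at infinity, and $\langle|\mathbf m|^2\rangle=m^2$. Its law is rotation invariant, so for $0<a<m$ the event $\{e\cdot\mathbf m>a\}$ has positive probability. Let $\mu'$ be $\mu$ conditioned on this event. Then $\mu'$ is translation invariant, has the same conditional laws as $\mu$, and satisfies $\int e\cdot\sigma_x\,d\mu'>a$.

Fix the variables outside $V$. The product of $(z_x-z_y)^M$ over the edges meeting $V$ is then a nonzero vector in the Hilbert space of $V$. It is annihilated by every $P_{xy}$ with $x,y\in V$. The measure associated with it as in Lemma 2 is the conditional law just described.

Average the corresponding vector states over the outside variables, distributed according to $\mu'$. We obtain a state on $V$ of zero energy in which $(-1)^xe\cdot\mathbf S_x$ has expectation greater than $(S+1)a$ for every $x\in V$. Take a weak limit point as $V\uparrow\mathbf Z^d$ and $a\uparrow m$. Rotating the resulting state gives a continuum of distinct ground states. ∎

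**10 Corollary** (absence of a gap).

*If $d\ge3$, the gap between the two lowest eigenvalues of $H_L$ tends to $0$ as $L\to\infty$ through even values.*

We use the exponential clustering theorem [8], [12]. For a bounded nearest neighbor interaction with a unique ground state and a gap at least $\delta>0$, it bounds the truncated correlation of two single-site observables of norm one by $Ce^{-\mathrm{dist}(x,y)/\xi}$. The constants depend on $\delta$, the interaction and $d$, but not on $L$.

The expectation of $\mathbf S_x$ in $\Phi_L$ is zero. If the gap were at least $\delta$ along a sequence of values of $L$, a limit state along that sequence would satisfy $\omega(\mathbf S_0\cdot\mathbf S_x)\to0$. This contradicts Theorem 8. ∎

**11 Remarks.**

(a) Since $\Phi_L$ has total spin zero, Lemma 2 gives
$$\sum_x(-1)^x\int\sigma_0\cdot\sigma_x\,d\mu_L=\frac1{S+1}.$$
This is exactly the value of the bound in Proposition 7 at $k=(\pi,\dots,\pi)$.

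(b) In Theorem 8 the volume tends to infinity before the distance does. We have not obtained a lower bound for correlations at distances comparable to $L$ on the torus itself. We also leave open whether correlations decay exponentially for $d=2$.

## A. Appendix.

**A1 Lemma** (pressure).

*Let $\tau$ be a twist of period $N$, and let $\Gamma_1\subset\mathbf Z^d$ be a lattice of rank $d$. As $L\to\infty$ through multiples of $N$, the limit*
$$p(\tau)=\lim\frac{\log Z_{L\Gamma_1}(\tau)}{|\mathbf Z^d/L\Gamma_1|}$$
*exists, is finite, and does not depend on $\Gamma_1$.*

Some care is needed because the edge weights vanish at antipodal spins. Put
$$w_x(\sigma)=\prod_{y\sim x}\lambda_{\tau(x,y)}(\sigma)^\kappa .$$
These functions are bounded above and below by positive constants, uniformly in $x$. For a subset $V$ of the torus, or a finite subset of $\mathbf Z^d$, let
$$Y(V)=\int\prod_{\{x,y\}\subset V}(1+\sigma_x\cdot\sigma_y)^M\prod_{x\in V}w_x(\sigma_x)\,d\sigma_x ,$$
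where the first product is over edges. When $V$ is the whole torus, this is $Z_{L\Gamma_1}(\tau)$.

For $x\in V$, the ratio $Y(V)/Y(V\setminus\{x\})$ is an average of integrals
$$\int w_x(\sigma)\prod_{y\in V,\ y\sim x}(1+\sigma\cdot\sigma_y)^M\,d\sigma .$$
These are bounded above. They are also bounded below by a positive constant, by Jensen's inequality, because $\int\log(1+\sigma\cdot\sigma')\,d\sigma$ is finite and independent of $\sigma'$. Thus deleting one site changes $\log Y$ by a bounded amount.

Let $R\ge2$ be a multiple of $N$, and put $Q_R=\{1,\dots,R-1\}^d$. In a fundamental parallelepiped of $L\Gamma_1$, keep the translates of $Q_R$ by vectors of $R\mathbf Z^d$ that lie at distance at least 2 from the boundary, and delete all other sites. The fraction of sites deleted is $O(1/R)+O(R/L)$. No edge of the torus joins two of the remaining boxes, and each box contributes the factor $Y(Q_R)$. Since $|\log Y(Q_R)|=O(R^d)$, we obtain
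$$\frac{\log Z_{L\Gamma_1}(\tau)}{|\mathbf Z^d/L\Gamma_1|}=\frac{\log Y(Q_R)}{R^d}+O(1/R)+O(R/L).$$
The first term on the right depends neither on $L$ nor on $\Gamma_1$. Letting $L\to\infty$ and then $R\to\infty$ proves the lemma. ∎
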